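# The Meeks–Pérez–Ros bound for CMC foliations holds exactly up to dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Meeks, Pérez and Ros conjectured that the leaves of a CMC foliation of a complete manifold with $|\sec|\le1$ satisfy $|H|\le1$. We prove this in dimensions at most four and disprove it in every higher dimension. The counterexamples are real-analytic and already occur in $\mathbb H^5$. We also prove that $\operatorname{Ric}\ge-nK$ implies $H^2\le(1+n/4)K$ in dimension $n+1$, and that this order of growth in $n$ is optimal.

## 1. Introduction

Throughout, $M$ is a complete connected Riemannian manifold of dimension $n+1\ge2$. A *CMC foliation* is a smooth codimension one foliation whose leaves have constant mean curvature $H$, the constant depending on the leaf. Here $H$ is the average of the principal curvatures.

**Conjecture** (Meeks–Pérez–Ros 2008, [MPR, Conjecture 5.1(2)]). *If $|\sec_M|\le1$, then every leaf of a CMC foliation of $M$ has $|H|\le1$.*

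### Previous results

- Meeks, Pérez and Ros proved the conjecture for $M=\mathbb H^3$ [MPR].
- For compact $M$, the condition $\operatorname{Ric}\ge-nK$ implies $|H|\le\sqrt K$ [BKO, MP, SS1]. Sampaio and da Silva conjectured the same for complete $M$ [SS1].
- In October 2026, Sampaio and da Silva proved that CMC foliations of $\mathbb R^{n+1}$ are minimal [SS2].
- In November 2026, they proved that $\sec\ge-K$ implies $|H|\le(n+1)\sqrt K$ [SS3]. To my knowledge this is the best previous general bound.

### New results

**Theorem A.**

1. *If $n=4$ or $n\ge6$, then $\mathbb H^{n+1}$ has a real-analytic CMC foliation by properly embedded copies of $\mathbb R^n$, some of which have $H>1$. For even $n$, all leaves can be taken to have $H>1$.*
2. *There is a complete analytic metric on $\mathbb R^6$ with $-1\le\sec\le-4/5$ that has an analytic CMC foliation with $H>1$ on every leaf.*
3. *As $n\to\infty$, the space $\mathbb H^{n+1}$ has analytic CMC foliations with $\sup H\ge(1-o(1))\sqrt{n/27}$.*

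**Theorem B.** *If $\operatorname{Ric}_M\ge-nK$ with $K\ge0$, then every CMC foliation of $M$ satisfies*
$$|H|\le\sqrt{(1+n/4)K}.$$
*In particular, if $\operatorname{Ric}_M\ge0$, then all leaves are minimal.*

**Theorem C.** *If $\dim M\le4$, $\operatorname{Ric}_M\ge-n$, and $M$ has bounded sectional curvature, then every CMC foliation of $M$ satisfies $|H|\le1$.*

Thus **the conjecture is true if and only if $\dim M\le4$**. Theorem B improves both the hypothesis and the constant of [SS3], and it proves the case $K=0$ of the conjecture in [SS1]. By Theorem A(3), its order $\sqrt n$ is optimal. I do not know whether $\mathbb H^6$ itself carries a counterexample.

### Method

Our construction resembles an idea of B. Wang for quasi-Fuchsian manifolds [W]. There one begins with a family of equidistant hypersurfaces and replaces each by a CMC hypersurface. A comparison principle then orders the new hypersurfaces into a foliation with monotone mean curvature.

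We work with the tubes around a totally geodesic subspace of higher codimension. Z. Wang observed that such tubes can be stable with large mean curvature [ZW], but they degenerate at their core and so do not foliate. We replace each tube by a CMC graph asymptotic to it, using an ordinary differential equation of travelling-wave type in place of the flow in [W]. No result of [W] is used. Theorem B comes from comparing a leaf with perturbations of its equidistants.

Theorem C cannot follow from the stability of a single leaf, because $\mathbb H^4$ contains properly embedded stable hypersurfaces with $H>1$ [GMM]. Following Hong [Ho], we use $\mu$-bubbles to see that the relevant leaves resemble trees. We then show that such leaves cannot fill a mean convex region.

### Conventions

In Theorems B and C we pass to the universal cover. The foliation then has a unit normal $N$, and we put
$$h=\operatorname{div}N=nH.$$
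Volumes and areas are written $|\cdot|$. If $h$ is constant, the divergence theorem gives $|h|\,|B_r|\le\frac d{dr}|B_r|$, so $|H|\le\sqrt K$ by Bishop–Gromov. We may therefore assume in both theorems that $h$ is not constant.

## 2. Proof of Theorem A

### 2.1. A criterion

Write $n=k+m$ with $k,m\ge2$. Let $\psi>0$ be an even analytic function, nondecreasing on $[0,\infty)$. On $M=\mathbb H^k\times\mathbb R^{m+1}$ consider the complete metric
$$g=\psi(r)^2\,(ds^2+e^{2s}|dx|^2)+dr^2+\sinh^2r\,g_{S^m},\qquad (s,x)\in\mathbb R\times\mathbb R^{k-1}.$$
For $\psi=\cosh$, this is $\mathbb H^{n+1}$. The tube of radius $r$ has unnormalized mean curvature
$$\mu(r)=k\psi'/\psi+m\coth r .$$
For a number $h>0$, put $r_h=\inf\{r>0:\mu(r)\le h\}\in(0,\infty]$.

For a function $y=y(r)$, the unit vector field $y\,\partial_r-\psi^{-1}\sqrt{1-y^2}\,\partial_s$ has divergence $h$ exactly when
$$y'=G_h(r,y):=h-\mu y+\frac{k-1}{\psi}\sqrt{1-y^2}.\tag{1}$$
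With $y(0)=0$ and $W=\psi^k\sinh^m$, this is equivalent to
$$y(r)=r\int_0^1\frac{W(tr)}{W(r)}\Big(h+\frac{k-1}{\psi(tr)}\sqrt{1-y(tr)^2}\Big)dt .$$
The contraction principle for holomorphic functions gives a unique solution $y_h$ near $r=0$. It is odd in $r$ and analytic in $(r,h)$.

Since $G_h(r,0)>0>G_h(r,1)$ for $0<r<r_h$, the solution continues to $(0,r_h)$ with $0<y_h<1$. Define
$$s_h(r)=\int_0^r\frac{y_h}{\psi\sqrt{1-y_h^2}}\ \ge0 .$$
This function is even in $r$. Each graph $s=s_h(r)+\text{const}$ is therefore an analytic hypersurface, including along $r=0$. It is orthogonal to the vector field above, so it has $nH=h$.

The function $G_h$ is decreasing in $y\in[0,1]$. Hence a subsolution of (1) that starts at or below $y_h$ stays at or below $y_h$. In particular, $y_h$ and $s_h$ are nondecreasing in $h$.

Call $h$ *admissible* if $r_h=\infty$, or if $s_h(r)\to\infty$ as $r\uparrow r_h$. We will use the following test.

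$(*)$ Suppose $r_h<\infty$ and $\theta:[r_1,r_h]\to[0,\pi/2]$ is smooth, with $\theta(r_1)=0$ and $\theta(r_h)=\pi/2$. If $\sin\theta$ is a subsolution of (1), then $h$ is admissible.

Indeed, in this case $\sqrt{1-y_h^2}\le\cos\theta\le C(r_h-r)$, so the integral defining $s_h$ diverges.

**Proposition 1.** *Suppose $0\le h_-<h_+<\infty$, that $\mu>h_-$ everywhere, and that every $h\in(h_-,h_+)$ is admissible. Then $M$ has an analytic foliation by properly embedded copies of $\mathbb R^n$, with exactly one leaf of mean curvature $h/n$ for each $h\in(h_-,h_+)$.*

*Proof.* Choose an analytic diffeomorphism $\chi:(h_-,h_+)\to\mathbb R$ with $\chi'>0$, and set
$$L_h=\{r<r_h,\ s=s_h(r)+\chi(h)\}.$$
Fix $r\ge0$. The function $h\mapsto s_h(r)+\chi(h)$ is defined on $(h_-,\hat h)$, where $\hat h=\min\{h_+,\inf_{(0,r]}\mu\}$. It has positive derivative and tends to $-\infty$ as $h\downarrow h_-$.

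It also tends to $+\infty$ as $h\uparrow\hat h$. This is clear if $\hat h=h_+$. Otherwise $r_{\hat h}\le r$, and for every $r'<r_{\hat h}$ we have
$$\liminf_{h\uparrow\hat h}s_h(r)\ge s_{\hat h}(r').$$
The right side is unbounded because $\hat h$ is admissible.

So each point of $M$ lies on exactly one $L_h$. By the implicit function theorem, $h$ is an analytic submersion on $M$. Its level sets $L_h$ are closed, and each is a graph over $\mathbb R^{k-1}\times\{r<r_h\}\cong\mathbb R^n$. ∎

### 2.2. Hyperbolic space

Let $\psi=\cosh$, so that $\mu=k\tanh r+m\coth r$.

**Lemma 2.** *Let $k\ge m$, $0<c\le3/5$ and $\beta=mc+1/c$. Suppose that the inequalities*
$$\beta\le k\tau^2+(k-1)\tau,\qquad \beta\le(k-1)\sigma+c(k-m)\sigma^2,\qquad\text{where }\sigma=\frac{\tau}{\sqrt{1-\tau^2}},\tag{2}$$
*hold at some $\tau=\tau_0\in(0,\sqrt{m/k})$. Then every positive $h<h_+:=k\tau_0+m/\tau_0$ is admissible.*

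*Proof.* Assume $r_h<\infty$ and put $\tau=\tanh r_h$, so that $h=k\tau+m/\tau$. The function $kt+m/t$ decreases on $(0,\tau_0]$. Hence $\tau>\tau_0$, and (2) holds at $\tau$.

Define $\theta:[0,r_h]\to[0,\pi/2]$ by
$$u:=\frac{\tanh r}{\tau}=\frac{\sin\theta}{1+c\cos\theta}.$$
Put
$$z=\cos\theta,\qquad w=\frac1{\cosh r}=\sqrt{1-\tau^2u^2},\qquad q=\frac{z+c}{1+cz}=\sqrt{1-(1-c^2)u^2}.$$
Since $du/d\theta=(z+c)/(1+cz)^2>0$, the function $\theta$ is smooth and increases from $0$ to $\pi/2$. Direct computation gives
$$\theta'=\frac{w^2(1+cz)^2}{\tau(z+c)}\le\frac{w^2}{\tau c},\qquad h-\mu\sin\theta=z\Big(k\tau q-\frac{mc}{\tau}\Big).$$
The inequality uses $2c^2+c^3\le1$. It follows that $\sin\theta$ is a subsolution of (1) provided
$$k\tau^2q+(k-1)\tau w-mc-w^2/c\ge0 .$$
The left side is a concave function of $u^2\in[0,1]$. Its values at the two endpoints are
$$k\tau^2+(k-1)\tau-\beta\qquad\text{and}\qquad(1-\tau^2)\big[(k-1)\sigma+c(k-m)\sigma^2-\beta\big].$$
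Both are nonnegative by (2). Now apply $(*)$. ∎

For $m=2$, take $c=3/5$, so that $\beta=43/15$. For $m\ge3$, take $c=1/\sqrt m$, so that $\beta=2\sqrt m$.

**Even $n\ge4$.** Take $k=m=n/2$. Since $\beta<2m-1$, the inequalities (2) hold for $\tau_0$ close to $1$. For example, $\tau_0=0.98$ works in $\mathbb H^5$. Here $\mu>n$ everywhere and $h_+>n$. Apply Proposition 1 with $h_-=n$.

**Odd $n\ge7$.** Take $k=m+1$, so $m\ge3$. At $\tau=m/k$ we have $k\tau+m/\tau=n$, and the right sides of (2) are
$$\frac{2m^2}{m+1}\qquad\text{and}\qquad\frac{m^2}{\sqrt{2m+1}}+\frac{m^{3/2}}{2m+1}.$$
Both exceed $2\sqrt m$. For the second, its value at $m=3$ exceeds $4$, and for $m\ge4$ its first term suffices. So we may take $\tau_0$ slightly smaller than $m/k$, which gives $h_+>n$. Apply Proposition 1 with $h_-=0$. This proves part (1).

**Large $n$.** Take $m=\lfloor n/3\rfloor$ and $\tau_0=2\sqrt m/(k-1)$. Then (2) holds, and
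$$\frac{h_+}{n}>\frac{(k-1)\sqrt m}{2n}=(1-o(1))\sqrt{n/27}.$$
Proposition 1 with $h_-=0$ proves part (3).

### 2.3. Dimension six

Take $k=2$, $m=3$ and $\psi^2=1+\frac45\sinh^2r$. The curvature operator of this doubly warped product is diagonal on coordinate planes. Its eigenvalues are $-1$ and
$$-\frac{\psi''}{\psi}=-1+\frac1{5\psi^4},\qquad-\frac{1+\psi'^2}{\psi^2}=-1+\frac{\psi^2-1}{5\psi^4},\qquad-\frac{\psi'\coth r}{\psi}=-1+\frac1{5\psi^2}.$$
Thus $-1\le\sec\le-4/5$. With $t=\tanh r$,
$$\mu-5=\frac{5(1-t)^2(3+t)}{t(5-t^2)}>0 .$$
So $r_h$ is finite for $h>5$, and $r_h\to\infty$ as $h\downarrow5$. Also $\mu'=O(e^{-4r})$. Hence, with $C$ independent of $h$,
$$0\le\mu(r)-h\le C(e^{-4r}-e^{-4r_h})\qquad(1\le r\le r_h).$$

Fix $B\ge\max\{4C,100\}$, and take $h>5$ so close to $5$ that $e^{r_h}\ge4B$. The function $\alpha=B(e^{-2r}-e^{-2r_h})$ equals $\pi/2$ at some $r_1>1$. On $[r_1,r_h)$, the function $\cos\alpha$ is a subsolution of (1) exactly when
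$$2\alpha+2Be^{-2r_h}+(\mu-h)\cot\alpha\le h\tan(\alpha/2)+1/\psi .$$
This follows from $1/\psi\ge e^{-r}$ and the three estimates
$$2\alpha\le h\tan(\alpha/2),\qquad 2Be^{-2r_h}\le\tfrac12e^{-r},\qquad(\mu-h)\cot\alpha\le\frac{2C}{B}e^{-2r}\le\tfrac12e^{-r}.$$
By $(*)$, all $h>5$ close to $5$ are admissible. Proposition 1 with $h_-=5$ proves part (2). ∎

## 3. Proof of Theorem B

**Proposition 3.** *Let $0<K<(1+n/4)^{-1}$. There are $R,\delta>0$, depending only on $n$ and $K$, with the following property. Suppose $\operatorname{Ric}_M\ge-nK$. Let $\Omega\subset M$ be a closed domain whose boundary $\Sigma$ is a leaf with $h=n$, with $N$ pointing outward. Then for each $p\in\Sigma$, we have $h>n+\delta^2$ somewhere in $B_{R+1}(p)$.*

*Proof.* Write $B_r=B_r(p)$ and $d=d(p,\cdot)$. Suppose $h\le n+\delta^2$ on $B_{R+1}$, where $R\ge2$ and $\delta<1$ will be chosen below. The positive constants $c,c',C$ depend only on $n$ and $K$.

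For Lipschitz $\eta\ge0$ vanishing outside $B_{R+1}$, the divergence theorem applied to $\eta N$ gives
$$\int_\Sigma\eta\le\int_\Omega\big(|\nabla\eta|+(n+\delta^2)\eta\big).\tag{3}$$
For $x\in\Sigma$, let $\gamma_x(t)=\exp_x(-tN)$, and let $\tau(x)$ be the cut distance of $\Sigma$ along $\gamma_x$. The Heintze–Karcher inequality [HK] says that for $F\ge0$,
$$\int_\Omega F\le\int_\Sigma\int_0^{\tau(x)}F(\gamma_x(t))J(t)\,dt,\qquad J(t)=\Big(\cosh\sqrt Kt-\frac{\sinh\sqrt Kt}{\sqrt K}\Big)^n.\tag{4}$$
Here $0\le J\le1$ on $[0,\tau(x)]$.

*Step 1: area bounds.* By (3) and Bishop–Gromov,
$$|\Sigma\cap B_R|\le(n+2)|B_{R+1}|\le Ce^{n\sqrt KR}|B_1|.\tag{5}$$

Let $v(r)=|\Omega\cap B_r|>0$. By (3), $|\Sigma\cap B_r|\le v'+(n+1)v$ for almost every $r<1$. The local Sobolev inequality under a lower Ricci bound [MS] gives
$$|B_1|^{1/(n+1)}|E|^{n/(n+1)}\le C(|\partial E|+|E|)\qquad\text{for }E\subset B_1.$$
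Apply it to $E=\Omega\cap B_r$. The increasing function $\omega=v^{1/(n+1)}$ then satisfies $|B_1|^{1/(n+1)}\le C(\omega'+\omega)$. Integrating over $(0,1)$ gives $v(1)\ge c|B_1|$.

Points of $\Omega\cap B_1$ lie within distance $1$ of $\Sigma$. So (4) yields
$$|\Sigma\cap B_2|\ge v(1)\ge c|B_1|.\tag{6}$$

*Step 2: a test function.* Put $\kappa=n(1-K)$. The hypothesis on $K$ lets us fix $a$ with $n\sqrt K/2<a<\sqrt\kappa$. Fix $\vartheta>0$ with $(1-\vartheta)\kappa>a^2$, and let $\phi=(e^{-ad}-e^{-aR})_+$. On $B_R$,
$$\phi^2\ge(1-\vartheta)e^{-2ad}-\vartheta^{-1}e^{-2aR}.$$
By (5) and (6), we can therefore fix $R=R(n,K)$ so large that
$$\int_{\Sigma\cap B_R}(\kappa\phi^2-a^2e^{-2ad})\ge c'|B_1|.\tag{7}$$

*Step 3: moving the leaf inward.* Let $\rho=d(\cdot,\Sigma)$, and assume $\delta$ is small. For $\epsilon>0$ set
$$\eta=\min\{1,(\delta\phi-\rho)_+/\epsilon\}.$$
The function $t-\delta\phi(\gamma_x(t))$ is strictly increasing in $t$. If $x\notin B_R$, then $\eta$ vanishes on $\gamma_x([0,\tau(x)])$. If $x\in B_R$, this function has a unique zero
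$$s(x)=\delta\phi(x)+O(\delta^2)\in(0,\delta].$$
On $\gamma_x([0,s(x)])$ we have $|\delta\nabla\phi|\le b(x):=\delta ae^{-ad(x)+a\delta}$.

For a unit vector $e$ and a vector $\xi$ with $|\xi|\le b<1$, one has $|e-\xi|\le(1-\langle e,\xi\rangle)/\sqrt{1-b^2}$. Taking $e=\nabla\rho$ and $\xi=\delta\nabla\phi$, we obtain almost everywhere
$$|\nabla\eta|\le-(1-b^2)^{-1/2}\,\frac d{dt}\eta(\gamma_x(t)).$$
Insert this into (3) and (4), and let $\epsilon\to0$. The integrands are nonnegative, so a cut point before $s(x)$ only helps. We get
$$|\Sigma\cap B_R|\le\int_{\Sigma\cap B_R}\Big[\frac{J(s)}{\sqrt{1-b^2}}+(n+\delta^2)\int_0^sJ\Big].$$
Since $J(s)+n\int_0^sJ=1-\kappa s^2/2+O(s^3)$, it follows that
$$\frac{\delta^2}2\int_{\Sigma\cap B_R}(\kappa\phi^2-a^2e^{-2ad})\le C\delta^3|\Sigma\cap B_R| .$$
For small $\delta=\delta(n,K)$, this contradicts (5) and (7). ∎

*Proof of Theorem B.* Suppose the bound fails. After reversing $N$ if necessary, Sard's theorem gives a point $p_0$ such that $H_0=H(p_0)$ is a regular value of $H$ with $H_0>\sqrt{(1+n/4)K}$. Choose $K'$ with $K/H_0^2<K'<(1+n/4)^{-1}$, and take $R,\delta$ from Proposition 3 for $K'$.

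Suppose $H_j=H(p_j)\ge H_0$ is a regular value. The leaf through $p_j$ is a component of a regular level set. It is therefore properly embedded, and it separates the simply connected manifold $M$. Apply Proposition 3 to the metric $H_j^2g$, and then apply Sard's theorem again. This gives a point $p_{j+1}$ such that $H_{j+1}=H(p_{j+1})$ is a regular value and
$$H_{j+1}>(1+\delta^2/n)H_j,\qquad d(p_j,p_{j+1})\le(R+1)/H_j .$$
The sequence $(p_j)$ converges while $H(p_j)\to\infty$, a contradiction. ∎

## 4. Proof of Theorem C

### 4.1. Tools

Besides standard comparison geometry and elliptic theory, we use four results.

**(T1) Stable Bernstein theorem** [FS, CL1]. For $n\le3$, a complete connected two-sided stable minimal immersion into $\mathbb R^{n+1}$ is flat.

**(T2) $\mu$-bubbles** [SY; CL2, Lemma 24]. For each $\lambda>0$ there is $D$ with the following property. Let $Q$ be a compact connected oriented $n$-manifold with nonempty boundary, such that
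$$\int|\nabla\varphi|^2+\tfrac12\operatorname{Scal}\varphi^2\ge\lambda\int\varphi^2$$
for all $\varphi$ vanishing on $\partial Q$.

- If $n\le2$, then every point of $Q$ is within distance $D$ of $\partial Q$.
- If $n=3$, then $\partial Q$ has a neighbourhood, contained in its $D$-neighbourhood, whose other boundary components are spheres of diameter at most $D$.

The lemma in [CL2] is stated for connected $\partial Q$, but its proof gives this conclusion without that assumption.

**(T3) Collapse** [CFG]; see also [An]. Given $\Lambda$ and $r$, there are $v_0,r'>0$ with the following property. Let $Y$ be a complete noncompact oriented 3-manifold with $|\sec|\le\Lambda$. If $|B_1(p)|<v_0$, then $B_r(p)$ lies in a compact connected Seifert fibred submanifold of $B_{r'}(p)$. This submanifold has nonempty boundary, so it is irreducible.

**(T4) Novikov's theorem** [No; CC, Chapter 9]. A *vanishing cycle* is a smooth family of leafwise loops $\alpha_t$, $0\le t\le1$, moving transversally, such that $\alpha_t$ is null-homotopic in its leaf exactly when $t>0$. If a transversally oriented codimension one foliation has no vanishing cycle, then its leaves are $\pi_1$-injective and no closed transversal is null-homotopic. The proof takes place near a compact disc, so it applies to noncompact manifolds of any dimension.

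### 4.2. Almost stability

Suppose Theorem C fails. By Theorem B, $h$ is bounded, and after reversing $N$ if necessary we have $h_0:=\sup h\in(n,\infty)$.

Let $A$ be the second fundamental form of the leaves, and let $V=|A|^2+\operatorname{Ric}(N,N)$. If $t$ is a local leaf parameter increasing along $N$ and $f=1/|\nabla t|$, then the variation formula for mean curvature reads
$$\Delta_Lf+Vf=-h'(t),\qquad N(h)=h'(t)/f .\tag{8}$$
In particular, the sign of $N(h)$ is constant on each leaf.

The field $X=\nabla_NN=-\nabla^L\log f$ satisfies $\operatorname{div}_LX=|X|^2+V+N(h)$. Multiplying by $\varphi^2$ and integrating by parts gives
$$\int(V+N(h))\varphi^2\le\int|\nabla\varphi|^2 .\tag{9}$$
This holds for compactly supported $\varphi$ on any manifold mapped into a leaf by a local isometry.

On a leaf with $N(h)<0$, we take $f=-1/N(h)$, so that $\Delta_Lf+Vf=1$. Wherever $A$ and $\sec_M$ are bounded, the leaf has bounded curvature and $|\Delta_L(f+1)|\le C(f+1)$. Moser's Harnack inequality then gives
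$$f(x')+1\le C_r\,(f(x)+1)\qquad\text{if }d_L(x,x')\le r.\tag{10}$$

**Lemma 4.** *$|A|$ is bounded, and $N(h)\le0$ on $\{h>n\}$.*

*Proof.* Suppose $|A|$ is unbounded. Point selection gives points $x_i$ and rescaled metrics with
$$|A|(x_i)=1,\qquad|A|\le2\text{ on }B_i(x_i),\qquad\sup|\sec|\to0,\qquad\sup|h|\to0.$$
Apply the mean value theorem on a trajectory of $N$ from $x_i$ of length $(\sup|h|)^{1/2}$. This gives $y_i$ with $d(x_i,y_i)\to0$ and $N(h)(y_i)\to0$. By (10), $N(h)\ge-o(1)$ on leafwise balls of any fixed radius about $y_i$.

Pull back by $\exp_{x_i}$ and use harmonic coordinates. The metrics subconverge in $C^{1,\alpha}$ to the Euclidean metric, and the leaves are locally graphs with uniform $C^{2,\alpha}$ bounds. The graphs through $x_i$ and $y_i$ subconverge in $C^2$ to minimal graphs that touch without crossing. These coincide by the maximum principle, so $|A|(y_i)\to1$.

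The leaves through $y_i$ thus subconverge to a complete, two-sided, nonflat minimal immersion. It is stable by (9), contradicting (T1).

Now suppose $N(h)>0$ on a leaf with $h>n$. There $V\ge h^2/n-n>0$, so by (8) the positive function $f=1/N(h)$ satisfies $\Delta_Lf\le-1$. The leaf is complete with bounded curvature, so this contradicts the Omori–Yau minimum principle. ∎

Since the leaves are disjoint and both $A$ and $\sec_M$ are bounded, $N$ is uniformly continuous with respect to parallel transport. We use this in Lemma 8.

Put $h_1=(h_0+n)/2$, and define $\lambda>0$ by $2\lambda=h_1^2/n-n$. Where $h\ge h_1$, the Gauss equation and the inequality $|A|^2\ge h^2/n$ give
$$V\ge2\lambda,\qquad V+\tfrac12\operatorname{Scal}_L=\tfrac12(\operatorname{Scal}_M+h^2+|A|^2)\ge2\lambda.\tag{11}$$

**Lemma 5.** *For each $R$ there is $\varepsilon\in(0,h_0-h_1)$ with the following property. Let $Y$ be the universal cover of a leaf in $U=\{h>h_0-\varepsilon\}$. Then every ball of radius $R$ in $Y$ carries a metric $g'$, with $g/4\le g'\le4g$, in which*
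$$\int|\nabla\varphi|^2\ge\lambda\int\varphi^2,\qquad\int|\nabla\varphi|^2+\tfrac12\operatorname{Scal}\varphi^2\ge\lambda\int\varphi^2\tag{12}$$
*for all compactly supported $\varphi$.*

*Proof.* Let $B$ be the leafwise $R$-ball about a point $x\in U$. By (9) and (11), it suffices to map $B$ into a leaf of $U$, distorting lengths by a factor of at most $2$, so that $N(h)\ge-\lambda$ on the image.

If $N(h)(x)=0$, use the identity. Otherwise put $f=-1/N(h)$ and $T=C_{2R}(1+1/\lambda)$. On $\{N(h)<0\}$, consider the flow of $\nabla h/|\nabla h|^2=-fN$. It raises $h$ at unit rate, so it maps pieces of leaves into leaves.

Follow the trajectory $x_t$ of $x$ until the first time $t_1\ge0$ at which $f(x_t)\ge T$. While $f(x_t)\le T$, the trajectory has bounded speed and $|\nabla h|\ge1/T$, so it can be continued. Since $h\le h_0$, the time $t_1$ exists and $t_1<\varepsilon$.

For $t<t_1$, as long as the flow distorts lengths on $B$ by at most $2$, (10) gives $f\le C_{2R}(T+1)$ on the image of $B$. The induced metric evolves by $\partial_tg=-2fA$. So if $\varepsilon$ is small, the flow exists on $B$ up to time $t_1$ with distortion at most $2$. At time $t_1$, (10) gives $f\ge1/\lambda$ on the image, as required. ∎

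Take $D$ from (T2), doubled to allow for the change from $g'$ to $g$. Fix
$$D_1=11D,\qquad\lambda_1=2^{-9}\lambda,\qquad w=\pi/\sqrt{\lambda_1},\qquad R=2w+3D_1,$$
and then fix $\varepsilon$ and $U$ by Lemma 5.

For $Y$ as in Lemma 5 and $p\in Y$, choose a compact connected smooth domain $Q$ with $B_{4D}(p)\subset Q\subset B_{5D}(p)$. Its boundary is nonempty, since otherwise $\varphi=1$ would violate (12). If $n\le2$, this already contradicts (T2).

From now on $n=3$. Then (T2) gives a compact connected domain $Q_p$ with
$$B_{3D}(p)\subset Q_p\subset B_{5D}(p),\tag{13}$$
whose boundary components are spheres of diameter at most $D$.

### 4.3. Geometry and topology of the leaves

**Lemma 6.** *Let $Y$ be the universal cover of a leaf in $U$.*

- (a) *If $Q\subset Y$ is compact and connected and $d(q,Q)>D_1$, then $q$ is separated from $Q$ by an embedded sphere of diameter at most $D$ lying in the $D_1$-neighbourhood of $Q$.*
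- (b) *$\int|\nabla\varphi|^2\ge\lambda_1\int\varphi^2$ for all compactly supported Lipschitz functions $\varphi$ on $Y$.*
- (c) *Some embedded sphere divides $Y$ into two noncompact parts.*
- (d) *Unit balls in $Y$ have volume at least $v$, where $v>0$ is independent of the leaf.*

*Proof.* (a) Let $\gamma$ be a shortest geodesic from $Q$ to $q$, and let $p=\gamma(6D)$. The domain $Q_p$ misses both $Q$ and $q$. Each of its boundary spheres separates $Y$, since $Y$ is simply connected. Say $Q$ lies behind the sphere $S^-$ and $q$ lies behind $S^+$.

By (13), $\gamma$ meets $S^-$ at a time at most $3D$, and it meets $S^+$ at a time at least $9D$. Hence $S^+\ne S^-$, and $S^+$ is the required sphere.

(b) Fix $o\in Y$ and put $\rho=d(o,\cdot)$. We claim that each component $Z$ of a set $\{a<\rho<a+w\}$ has diameter less than $R$. This is clear if $a\le D_1$.

Otherwise, apply (a) to $\overline B_{a-D_1}(o)$ and a point of $Z$. The resulting sphere lies in $\{a-D_1\le\rho\le a\}$, so it separates all of $Z$ from $o$. Following shortest geodesics to $o$, we see that every point of $Z$ is within $w+D_1$ of this sphere. This proves the claim.

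The functions $\varphi_1=\varphi\cos(\pi\rho/w)$ and $\varphi_2=\varphi\sin(\pi\rho/w)$ split into pieces carried by such components. Apply the first inequality in (12) to each piece and convert back to the metric $g$. This gives
$$2^{-8}\lambda\int\varphi^2\le\int|\nabla\varphi_1|^2+|\nabla\varphi_2|^2=\int|\nabla\varphi|^2+\frac{\pi^2}{w^2}\int\varphi^2,$$
which is (b).

(c) By (b), $Y$ has infinite volume. Suppose one side of a sphere $S$ of diameter at most $D$ has finite volume. On that side, test (b) with $\min\{1,d(\cdot,S)\}$, cut off near infinity. By Bishop's inequality, that side has volume at most a constant $V_0$ independent of $S$.

Let $Q$ be a closed ball with $|Q|>V_0$. Only finitely many components of $\{d(\cdot,Q)>D_1\}$ reach distance $D_1+1$ from $Q$, so one of them has infinite volume. By (a), a sphere of diameter at most $D$ separates this component from $Q$. Both sides of that sphere have volume greater than $V_0$, hence infinite volume.

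(d) The leaves have uniformly bounded curvature. Take $v_0,r'$ from (T3) with $r=2D$. Given $p\in Y$, apply (a) to $\overline B_{r'}(p)$ and a very distant point $q$. Let $p'$ be a point of the resulting sphere $S$.

Neither side of $S$ lies in $B_{r'}(p')$, because one contains $p$ and the other contains $q$. So $S$ bounds no ball in $B_{r'}(p')$, and (T3) gives $|B_1(p')|\ge v_0$. Since $d(p,p')\le r'+D_1$, Bishop–Gromov gives a uniform lower bound for $|B_1(p)|$. ∎

The next proof begins with a filling radius estimate of the kind introduced in [GL, SY].

**Lemma 7.** *The foliation of $U$ has no vanishing cycle.*

*Proof.* We first show that every loop $\alpha$ in $Y$ contracts within its open $(D_1+1)$-neighbourhood $\mathcal N$.

Choose a disc $u:\mathbb D^2\to Y$ filling $\alpha$. By Lemma 6(a), the compact set $u(\mathbb D^2)\setminus\mathcal N$ is covered by finitely many open sets $Y_i$, each disjoint from $\alpha$ and bounded by a sphere $S_i\subset\mathcal N$. For each $i$ in turn, redefine the current map on the preimage of $Y_i$ so that it takes values in $S_i$. This is possible because maps into $S^2$ extend from closed subsets of a compact metric space of dimension at most two. The final disc lies in $\mathcal N$ and still fills $\alpha$.

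Now suppose $\alpha_t$ is a vanishing cycle. For $t>0$, the loop $\alpha_t$ lifts to a loop of bounded length in the universal cover $Y_t$ of its leaf. This lift contracts in a ball, centred on it, whose radius is independent of $t$.

For each $r$, the $r$-balls about these centres project into a fixed compact subset of $M$, so they have uniformly bounded geometry. Along a sequence $t\to0$, the pointed manifolds $Y_t$ therefore converge smoothly to a complete manifold $Y_0$. Their projections converge to a local isometry from $Y_0$ into the leaf of $\alpha_0$, and the loops converge to a lift of $\alpha_0$. Since the contractions stay in balls of fixed radius, they transfer to $Y_0$. So $\alpha_0$ is null-homotopic in its leaf, a contradiction. ∎

Let $\widetilde U$ be the universal cover of a component of $U$. By (T4), its leaves are simply connected, so Lemma 6 applies to them. Moreover,
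$$\widetilde U\text{ contains no closed transversal.}\tag{14}$$
Each leaf therefore meets each foliation chart in at most one plaque. In particular, the leaves are properly embedded, and their areas in any fixed compact set are uniformly bounded.

The function $h$ is nonconstant on each component of $U$, since it is nonconstant on $M$. Choose a regular value $c>3$ attained on $\widetilde U$, and let $\Omega$ be a component of $\{h\ge c\}\subset\widetilde U$. It is a union of leaves, and it is complete in its path metric, which we now denote by $d$.

By Lemma 4, $N$ points outward along the nonempty boundary $\partial\Omega$. Since $c>3$ and $\operatorname{Ric}\ge-3$, Riccati comparison gives
$$d(\cdot,\partial\Omega)\le r_c:=\operatorname{arccoth}(c/3)\qquad\text{on }\Omega.\tag{15}$$
Fix a leaf $\Sigma\subset\partial\Omega$.

### 4.4. The ends of $\Sigma$ stay apart in $\Omega$

**Lemma 8.** *There is a proper $1$-Lipschitz function $b:\Omega\to\mathbb R$ with $b(\Sigma)=\mathbb R$.*

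*Proof.* Take a sphere $S\subset\Sigma$ from Lemma 6(c). Let $E$ be one closed side of $S$ in $\Sigma$, and let $F=\overline{\partial\Omega\setminus E}$. Put $u=d(\cdot,F)$.

*Claim: $u(x)\to\infty$ as $x\to\infty$ in $E$.*

The proof is a localized Frankel argument; compare [Ka]. Suppose the lower limit is $\ell<\infty$, and let $\epsilon>0$ be small. Choose a compact set $Q\supset S$ such that $u>\ell-\epsilon$ on $E\setminus Q$. Then choose $x_0\in E$ with $d(x_0,Q)>\ell+3$ and $u(x_0)<\ell+\epsilon$.

On the closed unit ball about $x_0$ in $\Sigma$, the function
$$u+2\epsilon\,d_\Sigma(x_0,\cdot)^2\tag{16}$$
attains its minimum at an interior point $x$, and $0<u(x)<\ell+\epsilon$. Let $\gamma$ be a shortest path in $\Omega$ from $x$ to $F$, ending at $y$. It avoids $Q$, and it is $C^1$ [AA]. By first variation, the component of $\gamma'(0)$ tangent to $\Sigma$ has norm at most $4\epsilon$.

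Because $N$ is uniformly continuous, $\langle\gamma',N\rangle<0$ for a time independent of $\epsilon$. So for small $\epsilon$, the path $\gamma$ does not meet $\partial\Omega$ at any time in $(0,2\epsilon]$. It cannot meet $E$ later, because by then $u<\ell-\epsilon$. Thus $\gamma$ is a geodesic that lies in the interior except at its endpoints. It meets $F$ orthogonally, and $F$ has no focal point along it before $x$.

Bend $F$ slightly outward near $y$. This gives a hypersurface $F'$ tangent to $F$ at $y$, with shape operator $A-\epsilon I$ there. It has no focal point along $\gamma$, up to and including $x$. The distance $\rho$ along normal geodesics from $F'$ is therefore smooth near $x$. It satisfies $\rho\ge u$ on $\Sigma$ near $x$, with equality at $x$.

For small $\epsilon$ we have $c-3\epsilon>3$. Riccati comparison then gives $\Delta\rho\le0$ and $\nabla^2\rho\le Cg$ at $x$, with $C>0$ independent of $\epsilon$. Let $\theta=O(\epsilon)$ be the angle between $\nabla\rho$ and $N$ at $x$. Since $\nabla^2\rho(\nabla\rho,\cdot)=0$, diagonalizing $\nabla^2\rho$ gives
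$$\operatorname{tr}_{T\Sigma}\nabla^2\rho\le\cos^2\theta\,\Delta\rho+3C\sin^2\theta .$$
Hence
$$\Delta_\Sigma\rho=\operatorname{tr}_{T\Sigma}\nabla^2\rho-c\cos\theta\le-c+O(\epsilon).$$
Laplacian comparison on $\Sigma$ bounds $\Delta_\Sigma\, d_\Sigma(x_0,\cdot)^2$ above by a uniform constant, in the support sense. For small $\epsilon$, the function (16) thus has an upper support function with negative Laplacian at its minimum. This contradiction proves the claim.

Let $Z=\{z\in\Omega:d(z,E)=d(z,F)\}$. By (15), each $z\in Z$ is within $r_c$ of a point of $E$ at which $u\le2r_c$. So $Z$ is compact by the claim.

Define $b=d(\cdot,Z)$ where $d(\cdot,E)\le d(\cdot,F)$, and $b=-d(\cdot,Z)$ elsewhere. This function is proper and $1$-Lipschitz. It is unbounded above on $E$ and unbounded below on $\Sigma\setminus E$. ∎

### 4.5. The contradiction

Call a leaf $L\subset\Omega$ *long* if $b(L)=\mathbb R$. The leaf $\Sigma$ is long.

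*Step 1: there is $T$ such that every leaf with $b(L)\supset[-T,T]$ is long.*

Suppose $b$ is bounded above on $L$. Then $\min\{1,b_+\}$ has compact support on $L$, and Lemma 6(b) gives
$$\lambda_1\,|L\cap\{b\ge1\}|\le|L\cap\{0\le b\le1\}|\le C,$$
with $C$ independent of $L$. If $b(L)\supset[0,T]$, then $L\cap\{b\ge1\}$ contains $\lfloor T/2\rfloor$ disjoint leafwise unit balls. By Lemma 6(d), this is impossible for large $T$. The same argument applies to $-b$.

*Step 2: every leaf of $\Omega$ passing close enough to a given point of a long leaf is long.*

A leafwise path through that point, joining $\{b<-T\}$ to $\{b>T\}$, lifts to nearby leaves. Now apply Step 1.

*Step 3: there is a compact set $P\subset\Omega$ such that the leaves meeting $P$ are exactly the long leaves.*

A long leaf contains a path in the compact set $\{|b|\le T\}$ from $\{b=-T\}$ to $\{b=T\}$. Cover this compact set by finitely many relatively compact foliation charts. The leaf has at most one plaque in each chart. So the endpoints of the path can be joined within the leaf by a path of length at most a constant $\ell_0$ independent of the leaf.

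Let $P$ be the set of initial points of all leafwise paths in $\Omega$ of length at most $\ell_0$ from $\{b=-T\}$ to $\{b=T\}$. It is compact by Arzelà–Ascoli, and it has the required property by Step 1.

*Step 4: a closed transversal.*

For $x\in P$, let $O_x\subset\widetilde U$ be the open set of endpoints of nontrivial positively oriented transversals that start on the leaf through $x$.

Given $y\in P$, move $y$ slightly along $-N$. We stay in $\Omega$, and by Step 2 we arrive on a long leaf. That leaf meets $P$ at some point $x$, and then $y\in O_x$. So the sets $O_x$ cover the nonempty compact set $P$.

Choose a finite subcover $O_{x_1},\dots,O_{x_j}$. Every $x_i$ lies in some $O_{x_{i'}}$, so these relations contain a cycle. This gives a loop made of positively oriented transversals and leafwise paths. Such a loop can be perturbed to a closed transversal, contradicting (14). Theorem C is proved. ∎
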